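\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{hyp}[thm]{Hypothesis}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathbb D}
\newcommand{\K}{\mathsf K}
\newcommand{\G}{\mathsf G}
\newcommand{\F}{\mathsf F}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\T}{\mathcal T}
\newcommand{\m}{\mathfrak m}
\newcommand{\Wi}{\mathbf W}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\cc}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Frac}{Frac}
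\begin{document}

\title{Landau-Ginzburg vacua and the irrationality of ample divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A divisor $X$ in a projective manifold $Y$ is the geometric phase of a gauged $\sigma$-model with a Lagrange multiplier type superpotential. For a Fano hypersurface in projective space, physics predicts that the model also has a Landau-Ginzburg vacuum. We construct such a vacuum in the quantum K-theory of $X$ for arbitrary $Y$, and measure its central charge by the $p$-adic divisibility of a quantum Adams operation. This quantity is bounded by the dimension and leads to a birational invariant. As a consequence, every smooth ample divisor $X\subset Y$ of odd dimension at least three with $K_Y+2X$ big is irrational. The constant $2$ is optimal. In even dimension the same holds if the Hodge classes of $X$ come from $Y$.
\end{abstract}

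\maketitle
\tableofcontents

\section{Introduction}

In this paper we study what the Landau-Ginzburg phase of a gauged $\sigma$-model says about the birational geometry of its geometric phase. The question joins two subjects, and we first recall the relevant history of both.

Witten \cite{Wi} described a hypersurface $X=\{f=0\}\subset\PP^{n+1}$ of degree $d$ by a gauge theory whose superpotential is the product of $f$ with a Lagrange multiplier. The theory has a second phase, the Landau-Ginzburg model of $f$, whose mathematical form is due to Fan-Jarvis-Ruan \cite{FJR}. Tian-Xu \cite{TX} began a rigorous construction of the gauge theory, for Lagrange multiplier type superpotentials on K\"ahler manifolds, with the aim of relating the two phases. When $X$ is Fano, the $\sigma$-model of $X$ is expected to flow to the Landau-Ginzburg model together with some massive vacua. The central charge drops along the flow \cite{Za}, from $n$ to
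\begin{equation}\label{chat}
\hat c=(n+2)\Big(1-\frac2d\Big).
\end{equation}

The other subject is the rationality problem. Degeneration methods show that \emph{very general} members of many families are irrational (\cite{Ko}, \cite{Sc}, \cite{Ho}). Results about \emph{every} smooth member are much rarer. The classical ones use the intermediate Jacobian \cite{CG} or birational rigidity (\cite{IM}, \cite{dF}).

Katzarkov-Kontsevich-Pantev-Yu \cite{KKPY} connected the two subjects. By Iritani's blow-up formula \cite{Ir2}, the vacua (or \emph{atoms}) of a rational $n$-fold come from varieties of dimension at most $n-2$. This has given many new results on fourfolds and fivefolds (see \cite{BFGMP}, \cite{CCKKM}, \cite{CHL}, \cite{BGKM}), where the possible centers of blow-ups can be analyzed. One expects in every dimension that a vacuum of central charge greater than $n-2$ obstructs rationality. For weighted complete intersections this is a question of Katzarkov and Kontsevich, stated in \cite[Section 1.1]{CHL} and answered there in dimension four. We prove a theorem of this kind in all dimensions, for divisors in an arbitrary ambient manifold.

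\subsection{Main results of this paper}

Varieties are complex, smooth, projective and connected unless otherwise stated. Let $X\subset Y$ be a smooth divisor of dimension $n\ge2$.

\begin{hyp}\label{hyp}\hfill
\begin{enumerate}
\item[({\bf X1})] The normal bundle of $X$ is ample.
\item[({\bf X2})] Every rational Hodge class on $X$ is the restriction of a Hodge class on $Y$.
\end{enumerate}
\end{hyp}

\begin{thm}\label{main}
Assume Hypothesis \ref{hyp}.
\begin{enumerate}
\item If $K_Y+2X$ is big, then $X$ is not birational to $Z\times\PP^2$ for any $Z$. In particular $X$ is irrational.
\item If $2K_Y+3X$ is big, then $X$ is not ruled.
\end{enumerate}
\end{thm}

For ample divisors of odd dimension the hypothesis is automatic.

\begin{cor}\label{odd}
Let $X$ be any smooth ample divisor of odd dimension $n\ge3$ in a smooth projective variety $Y$. If $K_Y+2X$ is big, then $X$ is irrational.
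\end{cor}

The constant $2$ cannot be increased in any dimension. Indeed, a smooth divisor of bidegree $(1,e)$ in $\PP^1\times\PP^n$ is rational, and for $2e\ge n+1$ the divisor $K_Y+(2+\epsilon)X$ is ample for every $\epsilon>0$.

Corollary \ref{odd} applies, for instance, to all smooth odd-dimensional divisors of multidegree $(d_i)$ in $\prod_i\PP^{m_i}$ with $2d_i>m_i+1$ for all $i$. But it requires no knowledge of the Gromov-Witten invariants of $Y$. The variety $Y$ need not be Fano, and $X$ need not move. Allowing divisors which are not ample gives the following.

\begin{cor}\label{covers}
Let $H$ be an ample line bundle on a variety $Z$ of odd dimension $n\ge3$. Let $X\to Z$ be the cyclic cover of degree $k\ge2$ branched along any smooth divisor in $|kH|$. If $K_Z+(2k-1)H$ is big, then $X$ is irrational.
\end{cor}

Suppose $n$ is even and $X$ is very ample. Then ({\bf X2}) holds for very general $X$ in its linear system, unless the vanishing cohomology is of type $(n/2,n/2)$ (see \cite[Chapter 3]{Vo}). We do not treat the members with extra Hodge classes. For $n=2$ the cubic surface shows that ({\bf X2}) cannot simply be dropped.

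\subsection{Difficulties in bounding the central charge}

Zamolodchikov's inequality for central charges rests on unitarity, which is not available for the quantum cohomology of an arbitrary center of a blow-up. We use integrality instead. Givental's permutation-equivariant quantum K-theory is defined over $\Z$, and its connection has poles at all roots of unity. The residue at $q=1$ is quantum multiplication. The residue at a primitive $p$-th root of unity is a quantum deformation of the Adams operation $\Psi^p$. Such operations were studied for quasimaps by Bai-Lee \cite{BL} (see also \cite{KoS}), and they are K-theoretic relatives of quantum Steenrod operations \cite{SW}.

On an $n$-fold, $\Psi^p$ multiplies the class of a point by $p^n$. Accordingly we attach to each vacuum the $p$-adic valuation of the quantum Adams operation of its socle, and call it the \emph{depth}. For large $p$ the depth is at most the dimension (Theorem \ref{bound}). The number of vacua of depth at least $c$ obeys a fixed point formula for circle actions (Theorem \ref{fixed}). Hence it is a birational invariant if $c>n-2$.

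The second difficulty is to find a deep vacuum without computing anything. Let $K_Y+aX$ be pseudoeffective, with $1\le a<2$. We show that the quantum Lefschetz theorem forces a distinguished vacuum to exist. Its Adams operation is expressed by a series which the hypergeometric factors truncate in degree $p$, like a Hasse invariant. The coefficients of this series count curves through a very general point of $Y$, and a dimension count bounds their denominators. The outcome (Theorem \ref{LG}) is that the depth is at least
\[
n+2-2a.
\]
For hypersurfaces in projective space $a=(n+2)/d$, and this is \eqref{chat}. Physics serves only as motivation. All proofs are carried out with stable maps.

\subsection{Organization of the paper}

In Section \ref{sec2} we set up quantum K-theory and define the two residues. In Section \ref{sec3} we define depth and prove its birational properties. In Section \ref{sec4} we construct the Landau-Ginzburg vacuum of a divisor. The main results are deduced in Section \ref{sec5}. Appendix \ref{app} proves two foundational lemmas.

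\section{Quantum K-theory at roots of unity}\label{sec2}

\subsection{The target spaces}

We invert a positive integer $M$, which will be enlarged finitely many times. For a variety $V$, let $\K(V)$ be the part of $(K^0_{\rm top}(V)/{\rm torsion})[1/M]$ whose Chern characters are Hodge classes. It is stable under products, Adams operations and algebraic correspondences. For suitable $M$ the pairing $(\phi,\psi)=\chi(\phi\psi)$ on it is perfect, and it is a direct sum of submodules on which $\Psi^k$ acts by $k^i$, with $0\le i\le\dim V$.

Let $T=\C^*$, with standard character $\Lambda$, and put
\[
\D=\Z[1/M][\Lambda^{\pm1},(1-\Lambda^j)^{-1}:j\ge1].
\]
We use three kinds of targets. Each has a coefficient ring $\mathbb A$ and a free $\mathbb A$-module $\K$ with a perfect pairing.

\begin{enumerate}
\item[({\bf T1})] A variety $V$, with $\mathbb A=\Z[1/M]$ and $\K=\K(V)$.
\item[({\bf T2})] A pair $(V,N)$, where $N$ is a vector bundle on whose fibers $T$ acts with nonzero weights. Here $\mathbb A=\D$ and $\K=\K(V)\otimes\D$. The pairing is twisted by $1/\lambda_{-1}(N^\vee)$, and virtual structure sheaves are twisted by $1/\lambda_{-1}((R\pi_*f^*N)^\vee)$.
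\item[({\bf T3})] A $T$-variety $W$ which is an equivariant projective bundle over a variety with trivial action, or the blow-up of such a bundle along a smooth subvariety of a fixed component. We assume that the weights on the normal bundle $N_F$ of each fixed component $F$ are $\pm1$. Here $\mathbb A=\Z[1/M][\Lambda^{\pm1}]$, and $\K$ consists of the equivariant classes restricting to $\K(F)\otimes\mathbb A$ on each $F$.
\end{enumerate}
In case ({\bf T3}), the projective bundle and blow-up formulas show that $\K$ is free with perfect pairing, and that $\K\otimes\D=\bigoplus_F\K(F)\otimes\D$.

\subsection{The ground ring}

Let $\Gamma$ be the monoid of numerical classes of effective curves on a variety containing the target, graded by an ample class. Choose a basis $\{\phi_i\}$ of $\K$, with dual basis $\{\phi^i\}$. For each $i$ take a copy of the ring of symmetric functions over $\Z$, regarded as the free $\lambda$-ring on a generator $t_i$ of degree one. Its power sums are $\Psi^kt_i$.

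The \emph{ground ring} $R$ is the completion by degree of the tensor product of these rings with $\mathbb A[Q^\beta:\beta\in\Gamma]$. We set $\Psi^kQ^\beta=Q^{k\beta}$ and $\Psi^k\Lambda=\Lambda^k$. Let $R_+$ be the ideal of series without constant term, and let $\K_R=\K\otimes R$. Rings such as $R[q^{\pm1}]$ are always completed by degree. For a prime $p\nmid M$, the ring $R/p$ is a domain and $\Psi^p$ lifts its Frobenius map.

An \emph{input} is an element of $\K\otimes R_+[q^{\pm1}]$, for this or any other such ring $R$. It is \emph{primary} if it does not involve $q$. The \emph{generic input} is $t=\sum t_i\phi_i$. Substituting for $t$ a primary input congruent to $t$ modulo the Novikov variables and terms of degree at least two defines an automorphism of the $\lambda$-ring $R$.

The derivations $D_{k,i}=k\,\partial/\partial(\Psi^kt_i)$ preserve $R$. For $\phi=\sum c_i\phi_i\in\K_R$ put $D_k^\phi=\sum\Psi^k(c_i)D_{k,i}$. Then
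\begin{equation}\label{DPsi}
D_k^\phi\Psi^j=j\,\Psi^jD^\phi_{k/j}\ \text{ if }j\mid k,\qquad D_k^\phi\Psi^j=0\ \text{ otherwise}.
\end{equation}
Adding generators for the coefficients of $q^j\phi_i$, we define $D_k^{\phi(q)}$ in the same way.

\subsection{The fundamental solution}

We use the virtual structure sheaves of Lee \cite{Le} and the correlators of Givental \cite{GiI}. Let $\LL_i$ be the cotangent line at the $i$-th marking. For an input $t$ put
\[
\cc{\alpha_1,\dots,\alpha_l}_t=\sum_{\beta,m}Q^\beta\chi\Big([\Mb_{0,l+m}(V,\beta)/S_m],\ \OO^{\rm vir}\prod_{i\le l}ev_i^*\alpha_i(\LL_i)\prod_{i>l}ev_i^*t(\LL_i)\Big).
\]
For Laurent polynomial insertions this lies in $R$. Applying $D_k^\phi$ adds $k$ markings with insertion $\phi$ and takes the trace of their cyclic permutation. The geometric identities below come from identities of equivariant algebraic K-classes on powers of the target, so they are valid for topological insertions.

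Define
\[
J=1-q+t(q)+\sum_i\phi^i\cc{\tfrac{\phi_i}{1-q\LL}}_t,\qquad
S\phi=D_1^\phi J=\phi+\sum_i\phi^i\cc{\tfrac{\phi_i}{1-q\LL},\phi}_t .
\]
The coefficients of these series are quotients of elements of $\K[q^{\pm1}]$ by products of factors $1-q^j$, or $1-q^j\Lambda^b$ in case ({\bf T3}), with $j\ge1$. For primary $t$, the operator $S|_{Q=0}$ is multiplication by
\begin{equation}\label{classical}
\exp\sum_{k\ge1}\frac{\Psi^kt}{k(1-q^k)},
\end{equation}
see \cite{GiI}. We put $\T=S\cdot\K_R[q^{\pm1}]$ and $\langle f,g\rangle=(f(q),g(q^{-1}))$.

The next two lemmas are essentially due to Givental \cite{GiVII}. We need them with integral coefficients, and prove them in Appendix \ref{app}.

\begin{lemma}\label{lattice}
The pairing $\langle\cdot,\cdot\rangle$ is perfect on $\T$, with values in $R[q^{\pm1}]$. The vectors $J/(1-q)$ and $D_1^{\phi(q)}J$ lie in $\T$. Moreover
\[
(1-q^k)D_k^\phi S=S\,B_k^\phi(q),
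\]
where $B_k^\phi$ has entries in $R[q^{\pm1}]$.
\end{lemma}

\begin{lemma}\label{normal}
For a target of type {\rm({\bf T1})} or {\rm({\bf T2})} and any input $t$, there is a unique primary input $\tau$ with $S(t)=S(\tau)$.
\end{lemma}

\subsection{Two residues}

Take the generic input. Let $p\nmid M$ be a prime and $\zeta$ a primitive $p$-th root of unity. We define
\[
\theta_1(\phi)=B_1^\phi(1),\qquad\theta_p(\phi)=B_p^\phi(\zeta).
\]
These are matrices over $R$ and $R[\zeta]$. The first is linear in $\phi$ and the second is $\Psi^p$-semilinear. By \eqref{classical},
\begin{equation}\label{limit}
\theta_1(\phi)\equiv\phi\,\cdot,\qquad\theta_p(\phi)\equiv\Psi^p(\phi)\,\cdot\pmod{R_+}.
\end{equation}

The operators $\theta_1(\phi)$ commute, because the $D_{1,i}$ do. They are self-adjoint for the form $\langle S\cdot,S\cdot\rangle|_{q=1}$, because the derivatives of $\langle S\cdot,S\cdot\rangle$ have no pole at $q=1$. By \eqref{limit}, the map $\phi\mapsto\theta_1(\phi)1$ is bijective. It follows that every operator commuting with all $\theta_1(\phi)$ is one of them. Therefore
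\[
A=\theta_1(\K_R)
\]
is a commutative Frobenius algebra over $R$. In particular, over an algebraically closed field each local factor of $A$ has exactly one minimal ideal.

\begin{lemma}\label{chain}
Let $\tau$ be a primary input over another ground ring, and let $S'=S(\tau)U$, where $U$ and $U^{-1}$ are regular at $q=1$ and $q=\zeta$. Define $\theta_1',\theta_p'$ from $S'$ as above. Then
\[
\theta_k'(\phi)=U^{-1}\theta_k(D_1^\phi\tau)\,U,\qquad k=1,p,
\]
with $U$ evaluated at $q=1$ and $q=\zeta$ respectively.
\end{lemma}

\begin{proof}
For $k=1$ this is the chain rule. By \eqref{DPsi},
\[
D_p^\phi(S(\tau))=\big(D_p^{D_1^\phi\tau}S\big)(\tau)+\big(D_1^{D_p^\phi\tau}S\big)(\tau).
\]
After multiplication by $1-q^p$, neither the second term nor the derivative of $U$ contributes at $q=\zeta$.
\end{proof}

\section{Depth and birational invariance}\label{sec3}

\subsection{Deep vacua}

Choose an algebraically closed field $\Bbbk\supset R/p$, with ring of Witt vectors $\Wi(\Bbbk)$. The map $R\to\Bbbk$ has a unique lift $R\to\Wi(\Bbbk)$ which takes $\Psi^p$ to the Frobenius map. We extend $\theta_1$ linearly and $\theta_p$ semilinearly to $\K\otimes\Wi(\Bbbk)$. Let $v$ be the valuation of $\Wi(\Bbbk)[\zeta]$ with $v(p)=1$. The valuation of a vector or a matrix is the least valuation of its entries.

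A \emph{vacuum} is a homomorphism of $R$-algebras $\nu:A\to\Bbbk$. The algebra $A\otimes\Wi(\Bbbk)$ is a product of local rings indexed by the vacua.

\begin{defn}\label{deep}
A vacuum has \emph{depth at least $c$} if there is $s\in\K\otimes\Wi(\Bbbk)$ such that $\Wi(\Bbbk)\theta_1(s)$ is an ideal of its local ring and
\[
v(s)=0,\qquad v(\theta_p(s))\ge c.
\]
The number of such vacua is denoted by $\delta_{c,p}$.
\end{defn}

\begin{rem}\label{invariance}
This number does not change if $\Bbbk$ is enlarged to $\Bbbk'$. Indeed, $\Wi(\Bbbk)$ is integrally closed in $\Wi(\Bbbk')$. So the character of $A$ on a rank one ideal is defined over $\Wi(\Bbbk)$, and then so is the unique minimal ideal with that character.

Hence $\delta_{c,p}$ can be computed after any homomorphism of $\lambda$-rings which is injective modulo $p$, and after any invertible integral change of frames as in Lemma \ref{chain}. In particular it is independent of $M$. It is independent of $\Gamma$ as long as $N_1(V)$ injects into the ambient group of curve classes. It is unchanged if all weights are reversed. Finally $\delta_{c,p}(V,\OO)=\delta_{c,p}(V)$, since in genus zero twisting by a trivial bundle does not change $S$.
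\end{rem}

The main theorems of this section are the following.

\begin{thm}\label{bound}
Let $(V,N)$ be a target of type {\rm({\bf T2})}, with any $\Gamma$. If $c>\dim V$, then $\delta_{c,p}(V,N)=0$ for all large $p$.
\end{thm}

\begin{thm}\label{fixed}
Let $W$ be a target of type {\rm({\bf T3})}, and let $w_F$ be the sum of the weights of $N_F$. For every $c$ and all large $p$,
\[
\sum_Fw_F\,\delta_{c,p}(F,N_F)=0,
\]
where each $F$ carries the Novikov variables of $W$.
\end{thm}

\begin{thm}\label{birational}
Let $V$ be a variety of dimension $n$ and let $c>n-2$.
\begin{enumerate}
\item If $V'$ is birational to $V$, then $\delta_{c,p}(V')=\delta_{c,p}(V)$ for all large $p$.
\item If $V$ is birational to $Z\times\PP^k$ with $k\ge1$ and $\dim Z<c$, then $\delta_{c,p}(V)=0$ for all large $p$.
\end{enumerate}
\end{thm}

\subsection{Proof of Theorem \ref{bound}}

The idea is to move a minimal ideal along a curve to the classical limit \eqref{limit}.

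{\bf Step 1.} The minimal ideals of $A\otimes\overline{\Frac R}$ are defined over a finite extension of $\Frac R$. So we can find $h\in R\setminus\{0\}$ and an irreducible monic $f\in R[y]$ with the following properties. The ring $R'=R[1/h][y]/(f)$ is finite \'etale over $R[1/h]$, and the minimal ideals are spanned by $\theta_1(s_1),\dots,\theta_1(s_l)$, where each $s_j\in\K\otimes R'$ has a coordinate equal to $1$.

{\bf Step 2.} Give $\D[[x]]$ the operations $\Psi^kx=x^k$. There is a homomorphism of $\lambda$-rings $\rho:R\to\D[[x]]$ with $\rho(R_+)\subset(x)$ and $\rho(h)\ne0$. To see this, replace each $t_i$ by a sum of sufficiently many variables, so that $h$ stays nonzero. Then send these variables and the $Q^\beta$ to positive powers of $x$, chosen so that $h$ has a unique monomial of least order.

By Puiseux's theorem the roots of $\rho(f)$ are power series in $x^{1/e}$ for some $e$. By Newton's method their coefficients lie in a finitely generated $\D$-algebra. So they define homomorphisms
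\[
\rho':R'\to\D'((x^{1/e})),
\]
where $\D'$ is a domain, finite \'etale over $\D[1/h']$ for some $h'\ne0$. There are finitely many vectors $\rho'(s_j)$. After enlarging $h'$, the leading coefficient of each has a coordinate which is a unit of $\D'$. We exclude the finitely many primes dividing $h$ or $h'$.

{\bf Step 3.} Suppose $\delta_{c,p}>0$. Extend $R\to\Bbbk$ to $R'\to\Bbbk$, with kernel $\mathfrak q$. Since $R'$ is \'etale over $R[1/h]$, the canonical map $R\to\Wi(R/p)$ extends to $R'\to\Wi(R'/\mathfrak q)$. In $\Wi(\Bbbk)$, the vector $s$ of Definition \ref{deep} is a unit multiple of some $s_j$. So
\begin{equation}\label{closed}
v(\theta_p(s_j))\ge c.
\end{equation}
Expand $\theta_p(s_j)$ in the basis $(1-\zeta)^i$, $0\le i<p-1$. Then \eqref{closed} says that certain Witt coordinates of the coefficients vanish in $R'/\mathfrak q$. Therefore it remains true after any homomorphism from $R'/\mathfrak q$ to an algebraically closed field.

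{\bf Step 4.} Let $\Bbbk_0=\overline{\mathbb F_p(\Lambda)}$, and extend $\D\to\Wi(\Bbbk_0)$ to $\D'$. Let $\Bbbk_1$ be an algebraic closure of $\Bbbk_0((x^{1/e}))$. The ring $\Wi(\Bbbk_0)((x^{1/e}))$, with Frobenius lift $x^{1/e}\mapsto x^{p/e}$, embeds in $\Wi(\Bbbk_1)$ compatibly with Frobenius and valuations.

The map $(R/p)[1/h]\to\Bbbk_1$ induced by $\rho$ extends to the finite extension $R'/\mathfrak q$. The resulting map $R'\to\Wi(\Bbbk_1)$ extends $\rho$, so it is one of the maps $\rho'$. Write $\rho'(s_j)=x^b(u+\cdots)$, so that $v(u)=0$. By \eqref{limit},
\[
\theta_p(\rho'(s_j))\,1=x^{pb}(\Psi^pu+\cdots).
\]
Since $v(\Psi^pu)\le\dim V<c$, this contradicts \eqref{closed}.\qed

\subsection{Proof of Theorem \ref{fixed}}

Let $R$ be the ground ring of $W$, and let $R_\D$ be the same ring with coefficients in $\D$. Put
\[
\mathcal P=\Z[1/M][q^{\pm1},\Lambda^{\pm1},(1-q^j\Lambda^b)^{-1}:b\ne0].
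\]
Elements of $\mathcal P$ have values in $\D$ at $q=1$ and in $\D[\zeta]$ at $q=\zeta$. A superscript $F$ refers to the target $(F,N_F)$. The following adapts the localization argument of \cite{GiII}.

\begin{prop}\label{loc}
There are primary inputs $\tau_F$ over $R_\D$, congruent to $t|_F$ modulo the Novikov variables, and an invertible matrix $U$ with coefficients in $\mathcal P$, such that
\[
S^W=\Big(\bigoplus_FS^F(\tau_F)\Big)U.
\]
\end{prop}

\begin{proof}
We compute $J^W|_F$ by virtual localization \cite{KS}. Consider the fixed stable maps whose first marking goes to $F$.

Let $e_F(q)$ be the contribution of those for which the component carrying this marking is not mapped into $F$. On them $\LL_1$ has nonzero weight.

In the remaining maps, take the maximal connected subcurve which contains the marking and is mapped into $F$. It is a stable map to $F$, and the rest of the curve is an unordered collection of maps of the first kind attached to it. The deformations normal to $F$ give the twisting of ({\bf T2}). Smoothing an attaching node gives the factor $1/(1-\LL\LL')$, so each attached curve is inserted as $e_F(\LL)$. Thus
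\begin{equation}\label{Jloc}
J^W|_F=J^F(t|_F+e_F).
\end{equation}
The maps of the second kind give poles only at roots of unity. So $e_F$ is the part of the partial fraction expansion of $J^W|_F$ at the factors $1-q^j\Lambda^b$ with $b\ne0$. Such a factor and $1-q^i$ generate the unit ideal of $\D[q^{\pm1}]$. Hence $e_F$ has coefficients in $\mathcal P$. It vanishes at $Q=0$.

Now work up to a fixed degree, so that finitely many moduli spaces are involved. Let $g=(1-q^i)^i$ with $i$ sufficiently divisible. By the Kawasaki-Riemann-Roch formula \cite{To1}, insertions divisible by $g$ contribute zero to the correlators of $F$. Since $\mathcal P/(g)=\D[q]/(g)$, we may replace $t|_F+e_F$ by a Laurent polynomial input $t'$ congruent to it. Then \eqref{Jloc} holds modulo $g$.

Lemma \ref{normal} gives $\tau_F$ with $S^F(t')=S^F(\tau_F)$, and by uniqueness these are compatible as the degree grows. We may assume that $g$ clears the denominators of $(S^F)^{-1}$. Differentiating \eqref{Jloc} and using Lemma \ref{lattice}, we get $S^W\phi|_F\in\T^F\otimes\mathcal P$. This defines $U$. It is invertible because its constant term is the restriction map.
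\end{proof}

The inputs $\tau_F$ together form a system of free generators of $R_\D$. By Lemma \ref{chain},
\[
A^W\otimes R_\D\cong\prod_FA^F\otimes R_\D,
\]
compatibly with $\theta_p$. So the vacua of $W$ are those of the various $(F,N_F)$. By Remark \ref{invariance}, the condition of Definition \ref{deep} means the same on both sides.

Next we use the Seidel element \cite{Se}, in the form of a shift operator as in \cite{Ir1}.

\begin{prop}\label{seidel}
For each $\epsilon=\pm1$ there is $C\in A^W$ whose component in $A^F\otimes R_\D$ has the form $Q^{\beta_F}C_F$. Here the constant term of $C_F$ is multiplication by a class of rank $\pm\Lambda^{b_F}(1-\Lambda)^{-\epsilon w_F}$, for some $b_F\in\Z$.
\end{prop}

\begin{proof}
Let $E\to\PP^1$ be the bundle with fiber $W$ associated to $\OO(\epsilon)$. Lift the rotation of $\PP^1$ to $E$ so that it acts trivially on the fiber over $\infty$. On the fiber over $0$ it then acts through $T$. Each class in $\K$ induces an equivariant class on $E$. Its restriction to the fiber over $\infty$ is the original class, and its restriction to the fiber over $0$ is obtained by the substitution $\Lambda\mapsto q^{\pm1}\Lambda$, with a sign determined by $\epsilon$.

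We repeat the proof of Lemma \ref{lattice} with $E$ in place of $W\times\PP^1$, localizing for both tori. A fixed map consists of the constant section through a point of some $F$, with trees in the two fibers. The normal bundle of these sections is $\mathcal N_F=\bigoplus_wN_{F,w}\boxtimes\OO(\epsilon w)$. We obtain $\langle\mathbb SS\phi,S\psi\rangle\in R[q^{\pm1}]$, where
\[
(\mathbb Sf)|_F=Q^{\beta_F}\,\frac{\lambda_{-1}(N_F^\vee)}{\lambda_{-1}(R\Gamma(\PP^1,\mathcal N_F)^\vee)}\;f|_F(q^{\pm1}\Lambda,q).
\]
Here the classes of the sections have been translated by a common class so that all $\beta_F$ lie in $\Gamma$. At $q=1$ the fraction is $\prod_w\lambda_{-1}(N_{F,w}^\vee)^{-\epsilon w}$, which has the stated rank.

By Lemma \ref{lattice}, $\mathbb SS=S\,C(q)$ with $C(q)$ a matrix over $R[q^{\pm1}]$. Since $\mathbb S$ commutes with the $D_{1,i}$, the matrix $C=C(1)$ commutes with $\theta_1$. So it lies in $A^W$. Finally $\mathbb S$ preserves the summand belonging to each $F$, and $S^F$ has constant term the identity. The description of $C_F$ now follows from Proposition \ref{loc}.
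\end{proof}

We can now prove Theorem \ref{fixed}. Take $\Bbbk\supset R_\D/p$, and let $u\in\Bbbk$ be the product of $\nu(C)$ over the vacua $\nu$ of $W$ of depth at least $c$. Automorphisms of $\Bbbk$ over $R/p$ act on $\Wi(\Bbbk)$, commute with Frobenius and fix $R$. So they permute these vacua. Hence $u'=u^{p^j}$ lies in $\Frac(R/p)$ for some $j$. It is also integral over $R/p$. So there is a nonzero $h\in R/p$ with
\begin{equation}\label{almost}
h\,(u')^i\in R/p\quad\text{for all }i\ge0.
\end{equation}

Extend the valuation of $R_\D/p$ given by the degree to $\Bbbk$. By Proposition \ref{seidel}, every eigenvalue of $C_F$ equals $\pm\Lambda^{b_F}(1-\Lambda)^{-\epsilon w_F}$ up to terms of positive valuation. Thus the initial form of $u'$ is a monomial in $Q$ and $\Lambda$ times
\[
\pm(1-\Lambda)^{-\epsilon p^j\Sigma},\qquad\Sigma=\sum_Fw_F\,\delta_{c,p}(F,N_F).
\]
Initial forms of elements of $R/p$ have coefficients in $\mathbb F_p[\Lambda^{\pm1}]$. Letting $i\to\infty$ in \eqref{almost}, we find $\epsilon\Sigma\le0$. This holds for both signs, so $\Sigma=0$.\qed

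\subsection{Proof of Theorem \ref{birational}}

We write $\delta$ for $\delta_{c,p}$ with $p$ large. As in \cite{Ir2}, a variety and its blow-up will appear as the two ends of a circle action. In each case below, the curve classes of a fixed divisor inject into those of $W$.

Let $N$ be a line bundle on $V$, and let $B\subset V$ be a smooth divisor, possibly empty. Blow up $\PP(\OO\oplus N)$ along the copy of $B$ in the section at infinity. The fixed components are $(V,N)$, $(V,N^{-1}(-B))$ and $B$, with $w_F=1,-1,0$. Theorem \ref{fixed} gives
\[
\delta(V,N)=\delta(V,N^{-1}(-B))=\delta(V,N(B)),
\]
where the second equality is the case of the empty divisor. Every line bundle is a difference of smooth very ample divisors. Therefore
\begin{equation}\label{untwist}
\delta(V,N)=\delta(V,\OO)=\delta(V).
\end{equation}

Now let $\widetilde V$ be the blow-up of $V$ along a smooth center $Z$ of codimension $r\ge2$. Blow up $V\times\PP^1$ along $Z\times\{\infty\}$. The fixed components are $V$, $\widetilde V$ and $Z$, with $w_F=1,-1,r-1$. Since $\dim Z\le n-2<c$, the last one contributes nothing, by Theorem \ref{bound}. So $\delta(\widetilde V)=\delta(V)$ by Theorem \ref{fixed} and \eqref{untwist}. Part (1) follows from weak factorization \cite{AKMW}.

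For (2), let $T$ scale one homogeneous coordinate of $Z\times\PP^{k+1}$. The fixed components are the divisor $Z\times\PP^k$ and a copy of $Z$. The same argument gives $\delta(Z\times\PP^k)=0$.\qed

\section{The Landau-Ginzburg vacuum of a divisor}\label{sec4}

The main theorem of this section is the following.

\begin{thm}\label{LG}
Assume Hypothesis \ref{hyp}, and suppose that $K_Y+aX$ is pseudoeffective, with $1\le a<2$. Then for all large $p$, the variety $X$ has a vacuum of depth at least $n+2-2a$.
\end{thm}

Put $P=\OO_Y(-X)$ and $|\beta|=X\cdot\beta$. We call $|\beta|$ the $X$-degree of $Q^\beta$. By ({\bf X1}) the divisor $X$ is nef and big. Curves of $X$-degree zero are disjoint from $X$ and lie in a proper closed subset $Y_0\subset Y$.

Let $\partial Q^\beta=|\beta|Q^\beta$, and put
\[
\sigma=Pq^\partial,\qquad[x]_j=\prod_{i=1}^j(1-q^ix).
\]
The \emph{hypergeometric modification} of $f=\sum Q^\beta f_\beta$ is
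\[
\m f=\sum_\beta Q^\beta[P]_{|\beta|}f_\beta .
\]
It commutes with $\sigma$ and with the $D_{k,i}$, and
\begin{equation}\label{mQ}
\m(Q^\gamma f)=Q^\gamma\,\m([\sigma]_{|\gamma|}f).
\end{equation}

\subsection{The frame given by quantum Lefschetz}

For a root of unity $\eta$, put $q=\eta e^z$, and let $\T_\eta$ be the span of the columns of $S(\eta e^z)$ over $R_\C[[z]]$. Let $\F_kf(z)=(\Psi^kf)(k^2z)$, where $\Psi^k$ acts $\C$-linearly on $\K$ and $R$. We quote four results, for a primary input $t$ of $Y$ independent of $Q$.

\begin{enumerate}
\item[({\bf G1})] $\T_1$ is preserved by $\log\sigma=\log P+z\partial$.
\item[({\bf G2})] If $\eta$ has order $k>1$, then $\T_\eta$ is spanned by $\Delta_\eta\F_k(\T_1)$. Here $\Delta_\eta$ is a unit of $\K_\C[[z]]$, independent of $Q$ and $t$.
\item[({\bf G3})] For a scalar $t_0$, we have $J(t+t_0)=\exp\big(\sum_k\Psi^kt_0/k(1-q^k)\big)J(t)$. The same holds for $X$.
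\item[({\bf G4})] $(\m J^Y)|_X=J^X(\tilde t\,)$ for some input $\tilde t$, where $X$ carries the Novikov variables of $Y$.
\end{enumerate}

The first two come from the adelic characterization of $J$ (\cite{GT}, \cite[Theorem 1]{GiX}). It says that the expansion of $J$ at $1$ lies on the cone of fake quantum K-theory, and that its expansion at $\eta$ lies in the span of $\Delta_\eta\F_k$ of the tangent space at that point. Applying $D_1$, which kills the image of $\F_k$, and comparing constant terms, we see that the tangent space is $\T_1$ and that ({\bf G2}) holds. Then ({\bf G1}) is the divisor equation for this cone \cite[proof of Theorem 3]{GiX}. Statement ({\bf G3}) is \cite[Corollary 1]{GiX}. Statement ({\bf G4}) is the quantum Lefschetz theorem for a nef divisor (\cite[Theorem 6.7]{To2}; see also \cite[Theorem 3]{GiXI}). All four restrict to Hodge classes.

By ({\bf X2}) we can write $\K(Y)=\K'\oplus\K''$, where $\K''$ is the kernel of restriction to $X$ and $\K'\cong\K(X)$. Choose $\K'$ with a basis $\phi_0=1,\phi_1,\dots,\phi_r$ such that $\rk\phi_i=0$ for $i\ge1$. In the rest of this section $R$ has generators $t_1,\dots,t_r$ and the Novikov variables of $Y$. The symbols $S$ and $\T_\eta$ refer to $Y$, at the input $t=\sum_{i\ge1}t_i\phi_i$. Define
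\[
I\phi=(\m S\phi)|_X,\qquad\phi\in\K',
\]
and extend $I$ linearly over $R$.

The input $\tilde t$ is the Laurent polynomial part of $(\m J^Y)|_X-(1-q)$. So it is integral, and congruent to $t|_X$ modulo the Novikov variables. We have $I\phi_i=D_{1,i}(J^X(\tilde t\,))$ for $i\ge1$, and $I\phi_0=J^X(\tilde t\,)/(1-q)$ by ({\bf G3}). Lemmas \ref{lattice} and \ref{normal} give
\[
I=S^X(\tau)\,U,
\]
with $U$ invertible over $R[q^{\pm1}]$ and $\tau\equiv t|_X$ modulo the Novikov variables.

By ({\bf G3}), the residues of $X$ do not depend on the component of $\tau$ along $1$, and $\theta_k(1)$ is the identity. The other components of $\tau$ are free generators of $R$. Also $N_1(X)\to N_1(Y)$ is injective, by ({\bf X2}). By Lemma \ref{chain} and Remark \ref{invariance}, we may therefore compute depth on $X$ from the operators
\[
\theta_k(\phi_0)={\rm Id},\qquad\theta_k(\phi_i)=I^{-1}(1-q^k)D_{k,i}I\quad(i\ge1)
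\]
on $\K'_R$, evaluated at $q=1$ for $k=1$ and at $q=\zeta$ for $k=p$. We write $\G_q(\phi,\psi)=\langle I\phi,I\psi\rangle$. This form is perfect over $R[q^{\pm1}]$.

\subsection{Curves through a very general point}

For $\phi\in\K(Y)$ write
\[
\rk(S\phi)=\sum_\beta Q^\beta\ell_\beta(\phi).
\]
The assumption on $K_Y+aX$ is used only through the next proposition.

\begin{prop}\label{poles}
The series $\ell_\beta(\phi)$ have the following properties.
\begin{enumerate}
\item $\ell_0(\phi)=\rk\phi$, and $\ell_\beta(\phi)=0$ if $\beta\ne0$ and $|\beta|\le1$.
\item $\ell_\beta(\phi)$ has a pole of order at most $a|\beta|$ at $q=1$.
\item $\ell_\beta(\phi)$ has no pole at a root of unity of order $k>|\beta|$.
\end{enumerate}
\end{prop}

\begin{proof}
The value of $\ell_0$ follows from \eqref{classical}, since $\rk t=0$. Choose a very general point $y\in Y\setminus Y_0$. Every nonconstant map $\PP^1\to Y$ through $y$ is free. So its class $\beta_1$ satisfies
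\begin{equation}\label{free}
2\le-K_Y\cdot\beta_1\le a|\beta_1|.
\end{equation}
The rank of a class is its pairing with $\OO_y$. So for $\beta\ne0$, the series $\ell_\beta(\phi)$ is a sum of Euler characteristics on the fibers
\[
\mathcal M_y=ev_1^{-1}(y)\subset\Mb_{0,2+m}(Y,\beta).
\]
These are empty if $|\beta|\le1$, by \eqref{free} and $a<2$. This proves (1). Part (3) follows from (1) and ({\bf G2}), because $\rk\F_k(S\psi)$ is constant in $X$-degrees less than $k$.

To prove (2), embed $Y$ in a projective space with $y=[1:0:\dots:0]$, and let $e>0$ be the degree of $\beta$. Consider a stable map $f$ in $\mathcal M_y$, and let $C_1$ be the component containing $x_1$. A nonzero tangent vector at $x_1$ determines a rational function $w$ on the curve, with a simple pole at $x_1$ only and with $w(x_2)=0$. It is a coordinate on $C_1$.

Take the homogeneous coordinates of $f|_{C_1}$, and multiply them by $\prod(w-w_j)^{e_j}$, where the trees attached to $C_1$ sit at the points $w_j$ and have degrees $e_j$. We get polynomials $(f_0,f_1,\dots)$ in $w$, with $f_0$ monic of degree $e$ and the others of smaller degree. This construction is Givental's morphism to the space of quasimaps \cite{Gi96}, so it is regular in families. The coefficients of $w^{e-k}$, for $1\le k\le e$, are $S_m$-invariant sections of $\LL_1^k$.

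Suppose they all vanish. Then $C_1$ is contracted, and the only tree of positive degree is attached at $w=0$. By stability $C_1$ has another special point. So some marking $x_i$ with $i\ge3$ is mapped to $y$.

Next we bound the dimension of the cone of all tuples $(f_0,f_1,\dots)$ which occur. Let $\beta_1$ be the class of $C_1$, possibly zero. The maps $(\PP^1,\infty)\to(Y,y)$ of class $\beta_1$ depend on $-K_Y\cdot\beta_1$ parameters. At most $|\beta-\beta_1|$ trees have positive $X$-degree, and each adds one parameter $w_j$. A nonconstant tree of $X$-degree zero is attached at one of the finitely many points of $C_1$ mapped to $Y_0$. So the dimension is at most
\[
a|\beta_1|+|\beta-\beta_1|\le a|\beta|.
\]

Put $b=\lfloor a|\beta|\rfloor$. Then $b$ general weighted forms of a sufficiently divisible degree $N$ meet the closure of this cone only at the origin. They give $b$ invariant sections of $\LL_1^N$ whose common zeros lie in $\bigcup_{i\ge3}ev_i^{-1}(y)$. By the Koszul complex, any coherent class multiplied by $(1-\LL_1^{-N})^b$ is supported on this set.

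Such a class pairs to zero with the $m$ insertions $t$. Indeed, push it forward by the evaluation maps and compute the trace of a permutation by the Lefschetz formula. The result is an integral over algebraic cycles on each of which some coordinate equals $y$. The integrand contains the corresponding factor $\Psi^kt$, which vanishes at $y$.

Finally $(1-q^N)^b-(1-\LL_1^{-N})^b$ is divisible by $1-q\LL_1$. Hence $(1-q^N)^b\ell_\beta(\phi)$ has no pole at $q=1$.
\end{proof}

\subsection{The vacuum}

Here $q=e^z$. For $f\in\T_1$, the part of $\rk f$ of $X$-degree zero is regular in $z$, by Proposition \ref{poles}(1). Let $\varepsilon(f)$ be its value at $z=0$. Note that
\begin{equation}\label{eps}
\varepsilon(g(\sigma,z)f)=g(1,0)\,\varepsilon(f),\qquad g\in\C[[\sigma-1,z]].
\end{equation}
Such series act on $\T_1$ by ({\bf G1}), because $\log\sigma$ is nilpotent modulo $z$ and $R_+$.

Let $\T_1^X$ be the span of the vectors $I\phi_i$ over $R_\C[[z]]$, and define
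\[
\nu\Big(\sum_ix_i(z)I\phi_i\Big)=x_0(0).
\]

\begin{prop}\label{character}
For $f\in\T_1$ we have $(\m f)|_X\in\T_1^X$ and $\nu((\m f)|_X)=\varepsilon(f)$.
\end{prop}

\begin{proof}
We first work on $Y$. Let $\mathcal N$ be the free $R_\C[[z]]$-module spanned by the vectors $\m S\phi$, $\phi\in\K(Y)$. Let $\tilde\nu:\mathcal N/z\mathcal N\to R_\C$ be the linear map with $\tilde\nu(\m S\phi)=\rk\phi$.

Write $f=\sum Q^\gamma f_\gamma$, where each $f_\gamma$ is a combination of the vectors $S\phi$ with coefficients independent of $Q$. By \eqref{mQ} and \eqref{eps},
\[
\m f=\m f_0+\sum_{\gamma\ne0}Q^\gamma\m([\sigma]_{|\gamma|}f_\gamma),\qquad
\varepsilon(f)=\varepsilon(f_0)+\sum_{\gamma\ne0}Q^\gamma\varepsilon([\sigma]_{|\gamma|}f_\gamma).
\]
Since $[\sigma]_{|\gamma|}f_\gamma\in\T_1$, we can iterate. This gives $\m f\in\mathcal N$ and $\tilde\nu(\m f)=\varepsilon(f)$.

It remains to show that $\tilde\nu$ descends to $X$. Let $\phi\in\K''$. The part of $S\phi$ of $X$-degree zero restricts to zero on $X$, by \eqref{classical} and because nonconstant curves of $X$-degree zero avoid $X$. So this part is killed by $1-P=[\OO_X]$. Hence
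\[
(1-\sigma)S\phi=\sum_{|\gamma|\ge1}Q^\gamma g_\gamma,\qquad g_\gamma\in\T_1.
\]
Put
\[
\rho_\phi=\m S\phi-\sum_{|\gamma|\ge1}Q^\gamma\,\m([\sigma]_{|\gamma|-1}g_\gamma)\in\mathcal N.
\]
By \eqref{mQ} we have $(1-\sigma)\rho_\phi=0$. The operator $1-\sigma$ is injective in positive $X$-degrees. So $\rho_\phi$ is the part of $S\phi$ of $X$-degree zero, and $\rho_\phi|_X=0$.

Since $\rk\phi=0$, formula \eqref{eps} gives
\[
\tilde\nu(\rho_\phi)=-\sum_{|\gamma|=1}Q^\gamma\varepsilon(g_\gamma).
\]
Up to sign this is the value at $z=0$ of the part of $\rk((1-\sigma)S\phi)$ of $X$-degree one. It vanishes by Proposition \ref{poles}(1).

Finally $\rho_\phi\equiv\phi$ modulo $R_+$. So the vectors $\m S\phi_i$, together with the $\rho_\phi$ for $\phi$ in a basis of $\K''$, form a basis of $\mathcal N$. The proposition follows.
\end{proof}

Apply this to $f=(1-q)D_{1,i}S\phi$. The part of $\rk(S\phi)$ of $X$-degree zero is constant, so $\varepsilon(f)=0$. In the frame $I$ the functional $\nu$ is the rank on $\K'_R$. Thus $\rk\circ\,\theta_1(\phi_i)=0$ for $i\ge1$.

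Define $e\in\K'_R$ by $\G_1(e,\cdot)=\rk$. By self-adjointness, $\theta_1(\phi_i)e=0$ for $i\ge1$. These equations determine $e$ up to a scalar, since they make it orthogonal to the $r$ independent vectors $\theta_1(\phi_i)1$. The operator $\phi\mapsto\rk(\phi)e$ commutes with $A$. So there is $s\in\K'_R$ with
\begin{equation}\label{socle}
\theta_1(s)\phi=\rk(\phi)\,e.
\end{equation}
Then $\theta_1(s)$ spans an ideal of $A$. Modulo $R_+$, both $s$ and $e$ are the class of a point of $X$. In particular $v(s)=0$. The vacuum to which this ideal belongs is the \emph{Landau-Ginzburg vacuum}.

\subsection{The truncated series}

Let $\eta$ be a primitive $p$-th root of unity, and now put $q=\eta e^z$. By Proposition \ref{poles}(3) we can define
\begin{equation}\label{hasse}
\lambda_\eta(\phi)=\sum_{|\beta|<p}Q^\beta\,\ell_\beta(\phi)|_{q=\eta}\prod_{i=1}^{|\beta|}(1-\eta^i),\qquad\phi\in\K'.
\end{equation}
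Let $\F_pI$ be the matrix with columns $\F_p(I\phi_i)$, formed from the expansions of $I\phi_i$ at $q=1$.

\begin{prop}\label{frob}
There are a unit $\Delta'_\eta\in\K(X)_\C[[z]]$ and an invertible matrix $U_\eta(z)$ over $R_\C[[z]]$ such that
\begin{equation}\label{U}
I(\eta e^z)\,U_\eta(z)=\Delta'_\eta\,\F_pI.
\end{equation}
Moreover $\rk\circ\,U_\eta(0)^{-1}$ is a constant multiple of $\lambda_\eta$.
\end{prop}

\begin{proof}
For $f\in\T_1$ put $f^\sharp=\Delta_\eta\F_pf$. On each monomial one checks that $\sigma f^\sharp=(\sigma^{1/p}f)^\sharp$. Hence
\begin{equation}\label{sharp}
g(\sigma,z)f^\sharp=\big(g(\sigma^{1/p},z/p^2)f\big)^\sharp,\qquad g\in\C[[\sigma-1,z]].
\end{equation}

We compare the hypergeometric factors at $\eta$ and at $1$. The function
\[
\mathsf g(x,z)=\frac{\prod_{i=0}^{p-1}(1-xq^{-i})}{1-x^p}
\]
is a unit of $\C[[x-1,z]]$, and $\mathsf g(x,0)=1$. So there is a unit $\mathsf h\in\C[[x-1,z]]$ with
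\[
\mathsf h(x,z)=\mathsf g(x,z)\,\mathsf h(xe^{-pz},z).
\]
Indeed, $\log\mathsf g$ is divisible by $z$, and $1-e^{-pzx\partial_x}$ is $zx\partial_x$ times an invertible operator. Grouping the factors of $[P]_{pj}$ in blocks of $p$, we get
\[
\prod_{i=1}^{pj}(1-Pq^i)=\frac{\mathsf h(Pe^{pjz},z)}{\mathsf h(P,z)}\prod_{i=1}^j(1-P^pe^{p^2iz}).
\]
Put $\Delta'_\eta=(\Delta_\eta/\mathsf h(P,z))|_X$. The last identity says that
\[
(\m f^\sharp)|_X=\Delta'_\eta\,\F_p\big((\m f')|_X\big),\qquad f'=\mathsf h(\sigma^{1/p},z/p^2)f.
\]
Let $\mathcal N'$ be the span of the columns of $\Delta'_\eta\F_pI$. Let $\nu'$ take a vector of $\mathcal N'$ to the value at $z=0$ of its coefficient of index $0$. By Proposition \ref{character} and \eqref{eps},
\begin{equation}\label{nuprime}
(\m f^\sharp)|_X\in\mathcal N',\qquad\nu'\big((\m f^\sharp)|_X\big)=\mathsf h(1,0)\,\Psi^p\varepsilon(f).
\end{equation}

By ({\bf G2}) we can write
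\[
S\phi=\sum_{\gamma,\psi}Q^\gamma x_{\gamma,\psi}(z)\,(S\psi)^\sharp,
\]
where $\psi$ runs through a basis of $\K(Y)$ and the $x_{\gamma,\psi}$ are independent of $Q$. Put $c_\gamma=\sum_\psi x_{\gamma,\psi}(0)\rk\psi$. Apply $\m$ and use \eqref{mQ}, \eqref{sharp} and \eqref{nuprime}. We find that $I\phi\in\mathcal N'$ and
\[
\nu'(I\phi)=\mathsf h(1,0)\sum_\gamma Q^\gamma c_\gamma\prod_{i=1}^{|\gamma|}(1-\eta^i).
\]
The vectors $I\phi_i$ form a basis of $\mathcal N'$, since they do so modulo $R_+$. This gives \eqref{U}, and $\nu'\circ I=\rk\circ\,U_\eta(0)^{-1}$.

The product vanishes for $|\gamma|\ge p$. For $|\gamma|<p$, taking ranks in the expansion of $S\phi$ gives $\ell_\gamma(\phi)|_{q=\eta}=c_\gamma\rk\Delta_\eta(0)$. This proves the last assertion.
\end{proof}

\begin{prop}\label{formula}
For $\phi,\psi\in\K'$ we have
\[
\G_\zeta(\theta_p(s)\phi,\psi)=p^n\,\lambda_\zeta(\phi)\,\lambda_{\zeta^{-1}}(\psi).
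\]
\end{prop}

\begin{proof}
In this proof $\Psi$ denotes $\Psi^p$ acting on coefficients in $R$ only. Write $U=U_\zeta(0)$ and $\bar U=U_{\zeta^{-1}}(0)$.

Apply $(1-q^p)D_{p,i}$ to \eqref{U} and use \eqref{DPsi}. Since $p(1-e^{pz})/(1-e^{p^2z})\to1$ as $z\to0$, we get $\theta_p(\phi_i)=U\,\Psi(\theta_1(\phi_i))\,U^{-1}$. This is trivially true for $\phi_0$, so by semilinearity it holds for $s$. By \eqref{socle},
\begin{equation}\label{rankone}
\theta_p(s)\phi=\rk(U^{-1}\phi)\;U\Psi e.
\end{equation}

Next we compare pairings. Define $\omega\in\K(X)_\C[[z]]$ by
\[
\chi(\omega\xi)=\chi\big(\Delta'_\zeta(z)\Delta'_{\zeta^{-1}}(-z)\Psi^p\xi\big)\quad\text{for all }\xi\in\K(X).
\]
Put $\tilde I(z)=(\Psi I)(e^{p^2z})$. By \eqref{U},
\[
\G_{\zeta e^z}\big(U_\zeta(z)\phi,U_{\zeta^{-1}}(-z)\psi\big)=\big(\omega\tilde I(z)\phi,\tilde I(-z)\psi\big).
\]
The left side is regular in $z$, and the Gram matrix of $\tilde I$ is invertible. So $\omega\tilde I=\tilde I\,\Omega(z)$ with $\Omega$ regular, and
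\[
\G_\zeta(U\phi,\bar U\psi)=(\Psi\G_1)(\Omega(0)\phi,\psi).
\]

The class $\omega$ is independent of $Q$ and $t$. Applying $D_{p,i}$ to $\omega\tilde I=\tilde I\Omega$ shows that $\Omega(0)$ commutes with $\Psi(\theta_1(\phi_i))$. So it preserves the line spanned by $\Psi e$. Since $\omega-\rk\omega$ is nilpotent, the only eigenvalue of $\Omega(0)$ is the constant $\kappa=\rk\omega(0)$. Therefore
\[
\G_\zeta(U\Psi e,\psi)=\kappa\rk(\bar U^{-1}\psi).
\]

Together with \eqref{rankone} and Proposition \ref{frob}, this proves the formula up to a constant factor. To find the constant, take $\phi=\psi=1$ and reduce modulo $R_+$. Both $\lambda$'s become $1$. By \eqref{limit}, the left side becomes $\chi(\Psi^p\OO_x)=p^n$.
\end{proof}

\subsection{Proof of Theorem \ref{LG}}

Let $|\beta|<p$. The coefficients of $\ell_\beta(\phi)$ are quotients of elements of $\Z[1/M][q^{\pm1}]$ by products of cyclotomic polynomials. By Proposition \ref{poles}, the series $(1-q)^{\lfloor a|\beta|\rfloor}\ell_\beta(\phi)$ has no pole at any root of unity of $p$-power order. The values at $\zeta^{\pm1}$ of all other cyclotomic polynomials are $p$-adic units. Since $v(1-\zeta^i)=1/(p-1)$ for $p\nmid i$, the term of \eqref{hasse} indexed by $\beta$ has valuation at least
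\[
\frac{|\beta|-a|\beta|}{p-1}\ge1-a.
\]
The form $\G_\zeta$ is perfect over $R[\zeta]$. So Proposition \ref{formula} gives
\[
v(\theta_p(s))\ge n+2(1-a).
\]
Since $v(s)=0$ and $\theta_1(s)$ spans an ideal, the theorem follows.\qed

\section{Proof of the main results}\label{sec5}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose $K_Y+2X$ is big. Then $K_Y+aX$ is pseudoeffective for some $a\in[1,2)$. Put $c=n+2-2a$, so that $c>n-2$. By Theorem \ref{LG}, $\delta_{c,p}(X)\ge1$ for all large $p$. By Theorem \ref{birational}, $X$ is not birational to $Z\times\PP^k$ with $k\ge1$ and $\dim Z<c$. The case $\dim Z=n-2$ is part (1).

If $2K_Y+3X$ is big, we can take $a<3/2$. Then $c>n-1$, and part (2) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{odd}]
By the weak and hard Lefschetz theorems, $H^i(Y;\mathbb Q)\to H^i(X;\mathbb Q)$ is surjective for $i\ne n$. Hodge classes lift along surjections of polarizable Hodge structures. Since $n$ is odd, ({\bf X2}) holds.
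\end{proof}

\begin{proof}[Proof of Corollary \ref{covers}]
Let $Y=\PP(\OO\oplus H)$ be the compactified total space of $H$, with zero section $Z_0$ and section at infinity $Z_\infty\sim Z_0-H$. Then $X\sim kZ_0$ is disjoint from $Z_\infty$. Its normal bundle is the pull-back of $kH$, so ({\bf X1}) holds.

The complement of the branch divisor is affine. So the nontrivial eigenspaces of the covering group on $H^*(X;\C)$ are concentrated in degree $n$, which gives ({\bf X2}). Finally $K_Y=K_Z-Z_0-Z_\infty$, and hence
\[
K_Y+2X\sim_{\mathbb Q}\big(K_Z+(2k-1-\epsilon)H\big)+\epsilon Z_0+(2k-2-\epsilon)Z_\infty .
\]
For small rational $\epsilon>0$, the first and third terms are pseudoeffective and the second is big. So Theorem \ref{main} applies.
\end{proof}

\appendix

\section{Graph spaces and ancestors}\label{app}

\subsection{Proof of Lemma \ref{lattice}}

Consider stable maps to $V\times\PP^1$ of degree one over $\PP^1$. Let $\C^*$ rotate $\PP^1$, with character $q$ on the cotangent line at $0$. Use the input $t+[\OO_0]u+[\OO_\infty]u'$, where $u$ and $u'$ are inputs with new generators as coefficients. The generating series of equivariant Euler characteristics has integral Laurent polynomials in $q$ as coefficients. In case ({\bf T2}) this is understood after expansion in $\Lambda$.

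A fixed map is a constant section with trees over $0$ and $\infty$. A tree over $0$ contributes $1/(1-q\LL)$ for smoothing its node and $1/(1-q)$ for moving it. A single marking over $0$ contributes its insertion divided by $1-q$. So localization identifies the generating series with
\[
\frac{\big\langle J(t+(1-q)u),\ J(t+(1-q)u')\big\rangle}{(1-q)(1-q^{-1})}.
\]
Here the factors $1-q$ in front of $u$ and $u'$ are scalars, with $\Psi^kq=q^k$. Differentiate once in $u'$, and at most twice in $u$, at $u=u'=0$. We get $\langle f,S\psi\rangle\in R[q^{\pm1}]$ for all $\psi\in\K$ and for each of
\[
f=\frac{J}{1-q},\qquad f=D_1^{\phi(q)}J,\qquad f=(1-q^k)D_k^\phi S\phi'.
\]
In particular the Gram matrix of $S$ has entries in $R[q^{\pm1}]$. Its constant term is the pairing on $\K$, so it is invertible. It follows that each of these vectors $f$ lies in $\T$.\qed

\subsection{Proof of Lemma \ref{normal}}

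We may assume that $t=t'+(1-q^{-1})u(q)$, where $t'$ is primary and the coefficients of $t'$ and $u$ are free generators. We first prove the following claim. For each $\phi(q)$ there is $c\in\K\otimes R_+$ such that the derivations
\[
\xi_k=D_k^{(1-q^{-1})\phi(q)}-D_k^c,\qquad k\ge1,
\]
kill all two-point correlators.

Consider two markings, $k$ further markings which are permuted cyclically, and any number of markings with insertion $t$. For a marking $i$ of the cycle, let $\bar\LL_i$ be the cotangent line pulled back from $\Mb_{0,k+2}$. The trace of the cycle is additive in the inserted class, and
\[
(1-\LL_i^{-1})\phi(\LL_i)=(\bar\LL_i-1)\LL_i^{-1}\phi(\LL_i)+(1-\bar\LL_i\LL_i^{-1})\phi(\LL_i).
\]

The first term contributes zero. Indeed, take a curve in $\Mb_{0,k+2}$ fixed by the cycle. The special points on each of its components consist of one orbit of the stabilizer of that component and at most two fixed points. Such configurations have no moduli, so the fixed points of the cycle are isolated. At each of them the trace on $\bigotimes_i(\bar\LL_i-1)$ is $1-1=0$. We conclude by the Lefschetz formula on $\Mb_{0,k+2}$.

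In the second term, $1-\bar\LL_i\LL_i^{-1}$ is the class of the normal crossing divisor of prestable curves with a node separating $i$ from the other $k+1$ distinguished markings. The nodes of this kind on a given curve form a chain. So the structure sheaf of the divisor is resolved by those of the stacks on which $j\ge1$ of these nodes are chosen. The divisors for different $i$ are transverse, and the tensor product of their resolutions is equivariant under the cycle.

By the splitting property of $\OO^{\rm vir}$ \cite{Le}, we can push forward along the chains. This replaces the second term by the primary insertion
\[
c=\sum_{j\ge1}(-1)^{j-1}\mathbb E^j\phi,\qquad\mathbb E\phi=\sum_l\phi^l\cc{\phi_l,\phi}_t .
\]
It does not depend on $k$, and the claim follows.

Now put $\Theta(t)=\mathbb E1$. For a primary input, $\Theta(\tau)\equiv\tau$ modulo the Novikov variables and terms of degree at least two. So there is a unique primary input $\tau(t)$ with $\Theta(\tau(t))=\Theta(t)$, and it is integral. Since $S$ determines $\Theta$, this proves uniqueness.

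The input $\tau(t)$ is a series in the Novikov variables and the $\Psi^j\Theta(t)$. By the claim and \eqref{DPsi}, all $\Psi^j\tau(t)$ are killed by all $\xi_k$. So the same is true of $S(t)-S(\tau(t))$. This difference vanishes at $u=0$. By induction on the order in the variables $\Psi^ku$, it vanishes identically.\qed

\end{document}
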